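\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\nb}{\overline{\nabla}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ch}{\mathsf{C}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\arsinh}{arsinh}

\title[Large Deviations without Angular Cutoff]{Large Deviations for the $d$ Dimensional Kac Model without Angular Cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When molecules interact through a force of infinite range, the kernel $|v-v_\ast|^\gamma b(\theta)$ of the Boltzmann equation has a non-integrable singularity, of order $\nu\in(0,2)$, at grazing collisions. The published large deviation theory for Kac's particle system excludes such kernels, and even for integrable kernels its lower bounds cover only special paths. We prove a full large deviation principle for the empirical measure, with an explicit rate function, when $\gamma>-\min(d,4)$ and $\gamma+\nu<2$. This includes every inverse power force $r^{-s}$, $s>2$, in three dimensions, and it includes the paths that do not conserve energy. We also show that the statement is false when $\gamma+\nu\geq2$. The proof stores the missing energy in a hot component of vanishing mass, the device behind Einav's counter example to the many particle Cercignani conjecture.
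\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}
The velocity distribution of a dilute, spatially homogeneous gas in dimension $d\geq2$ obeys the Boltzmann equation
\begin{equation}\label{eq: boltzmann}
\begin{gathered}
\partial_t f=\int_{\R^d\times\mathbb{S}^{d-1}}B(v-v_\ast,\sigma)\left(f'f'_\ast-ff_\ast\right)dv_\ast d\sigma,\\
v'=\frac{v+v_\ast}{2}+\frac{|v-v_\ast|}{2}\sigma,\qquad v'_\ast=\frac{v+v_\ast}{2}-\frac{|v-v_\ast|}{2}\sigma.
\end{gathered}
\end{equation}
Here $d\sigma$ is the uniform probability measure, $f'_\ast=f(v'_\ast)$, and so on. Let $\theta$ be the angle between $z=v-v_\ast$ and $\sigma$. Throughout the paper
\begin{equation}\label{eq: kernel}
\begin{gathered}
B(z,\sigma)=|z|^\gamma b(\theta),\qquad b\in C((0,\pi]),\qquad C^{-1}\leq\theta^{d-1+\nu}b(\theta)\leq C,\\
0<\nu<2,\qquad \gamma>-\min(d,4).
\end{gathered}
\end{equation}
For $d=3$, a repulsive force $r^{-s}$ with $s>2$ gives such a kernel, with $\gamma=\frac{s-5}{s-1}$ and $\nu=\frac{2}{s-1}$ (see \cite{DMV}). In that case $\gamma+\nu<1$.

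Kac \cite{Kac} proposed to obtain the Boltzmann equation as the law of large numbers for $N$ randomly colliding particles. We use the following version of his model.
\begin{definition}\label{def: process}
Let $\alpha^N$ be the uniform probability measure on the Boltzmann sphere
\[\mathcal{S}^N=\Big\{(v_1,\dots,v_N)\in\R^{dN}\ \Big|\ \sum_i v_i=0,\ \sum_i|v_i|^2=dN\Big\}.\]
The Kac process with cutoff $\Lambda\in[1,\infty)$ starts from $\alpha^N$, and each pair $i<j$ collides with parameter $\sigma$ at rate $N^{-1}\min\left(B(v_i-v_j,\sigma),\Lambda\right)d\sigma$. Its empirical measure $\mu^N_t=N^{-1}\sum_i\delta_{v_i(t)}$ belongs to the weakly compact set
\[\mathcal{P}=\left\{\text{probability measures }\mu\text{ on }\R^d\ \big|\ \mu(v)=0,\ \mu(|v|^2)\leq d\right\}.\]
We fix $T>0$ and view $\mu^N$ as an element of the Skorokhod space $D([0,T];\mathcal{P})$. The process without cutoff, $\Lambda=\infty$, is any limit point of its law as $\Lambda\to\infty$ with $N$ fixed. Such limit points exist by Lemma \ref{lem: existence}.
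\end{definition}

The large deviation problem asks for the exponential order of the probability that $\mu^N$ follows a given path, whether or not that path solves (\ref{eq: boltzmann}). L\'eonard \cite{Leonard} proved an upper bound in 1995, for hard spheres and for cutoff Maxwell molecules. His dynamical cost is
\begin{equation}\label{eq: leonard}
\sup_\phi\left\{\ell_f(\phi)-\frac12\int_0^T\!\!\int Bff_\ast\left(e^{\nb\phi}-1\right)dv\,dv_\ast d\sigma\,dt\right\},
\end{equation}
where
\[\nb\phi=\phi'+\phi'_\ast-\phi-\phi_\ast,\qquad \ell_f(\phi)=f_T(\phi_T)-f_0(\phi_0)-\int_0^Tf_t(\partial_t\phi_t)dt.\]
Functionals of the same type were found by Rezakhanlou \cite{Rez} for a gas with finitely many velocities, by Bouchet \cite{Bouchet} through a formal argument for dilute gases, and by Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS} for Newtonian hard spheres over short times.

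The lower bound is much harder. Heydecker \cite{Hey} showed that a positive share of the energy can be held by $o(N)$ particles at finite exponential cost, and that L\'eonard's rate function misjudges the resulting paths. Basile, Benedetto, Bertini and Caglioti \cite{BBBC} corrected the static part of the rate function. Both papers prove the lower bound for paths whose collision flux has a finite second moment, a condition that forces conservation of energy. The paper \cite{BBBC} also covers a class of solutions of (\ref{eq: boltzmann}) with increasing energy. These are the closest results to ours.

All the rigorous results above need an integrable kernel, and we know of no large deviation bound for the kernels (\ref{eq: kernel}). The usual proof of the lower bound suppresses all collisions outside a compact set and then invokes uniqueness for the modified equation. Without cutoff the suppression has infinite cost. For $\gamma<-2$ there is a further difficulty, as the integral in (\ref{eq: leonard}) need not make sense. We therefore use a time symmetric form of the cost. Formally it is obtained from (\ref{eq: leonard}) by replacing $\phi$ with $\phi+\frac12\log f$ and adding the static cost $H(f_0)$.

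\begin{definition}\label{def: rate}
Let $\Ch(u)=\cosh u-1$. For a density $f\in\mathcal{P}$ put
\[H(f)=\int f\log f\,dv+\frac d2\log(2\pi e),\qquad \mathcal{D}(f)=\frac14\int B\left(\sqrt{f'f'_\ast}-\sqrt{ff_\ast}\right)^2dv\,dv_\ast d\sigma,\]
and put $H=\infty$ on measures without a density. For a weakly continuous path of densities in $\mathcal{P}$ put
\[\mathcal{R}(f)=\sup_{\phi\in C_c^\infty([0,T]\times\R^d)}\left\{\ell_f(\phi)-\frac12\int_0^T\!\!\int B\sqrt{ff_\ast f'f'_\ast}\;\Ch(\nb\phi)\,dv\,dv_\ast d\sigma\,dt\right\},\]
\begin{equation}\label{eq: rate}
I(f)=\frac{H(f_0)+H(f_T)}{2}+\int_0^T\mathcal{D}(f_t)dt+\mathcal{R}(f).
\end{equation}
On all other paths $I=\infty$.
\end{definition}
This way of writing a rate function is familiar from the general theory \cite{MPR} and from cutoff kinetic models \cite{BBBO,BBO}. Our main theorem is the following.
\begin{theorem}\label{thm: main}
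Assume (\ref{eq: kernel}) and $\gamma+\nu<2$. Let $\Lambda_N\in[1,\infty]$ be any sequence of cutoffs tending to infinity, the choice $\Lambda_N=\infty$ included. Then $I$ has compact sublevel sets, and for every Borel set $E\subset D([0,T];\mathcal{P})$
\[-\inf_{E^\circ}I\leq\liminf_{N\to\infty}\frac1N\log\PP(\mu^N\in E)\leq\limsup_{N\to\infty}\frac1N\log\PP(\mu^N\in E)\leq-\inf_{\overline{E}}I.\]
\end{theorem}
Write $M_a(v)=(2\pi a)^{-d/2}e^{-|v|^2/2a}$. The constant path $M_{1/2}$ shows only half of the energy of the particles. Its cost is $I=\frac d2\log2$, however large $T$ is. The same path shows that the condition on $\gamma+\nu$ is sharp.
\begin{theorem}\label{thm: sharp}
Assume (\ref{eq: kernel}), $\gamma+\nu\geq2$ and $\Lambda_N=\infty$. There is $c>0$ such that, for every $T$, the constant path $M_{1/2}$ has a neighbourhood $\mathcal{O}$ with
\[\limsup_{N\to\infty}\frac1N\log\PP(\mu^N\in\mathcal{O})\leq-\frac d2\log2-cT.\]
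\end{theorem}
The threshold $\gamma+\nu=2$ is also the one conjectured in \cite{DMV} for Cercignani's inequality.

The central idea comes from Einav \cite{Einav}, who in turn builds on Bobylev and Cercignani \cite{BC}. He tensorises a mixture of two Maxwellians, one of mass $\delta$ and temperature of order $1/\delta$, and restricts the product to the Boltzmann sphere. The hot component holds half of the energy, so the entropy per particle tends to $\frac d2\log2$, while the entropy production per particle is only $O(\delta\log\frac1\delta)$. We let such a component depend on time, so that it takes up whatever energy a given path loses and returns it when needed. Working it costs a factor $\log\frac1\delta$ per particle transferred, which is just affordable. Its own dissipation vanishes with $\delta$ when $\gamma+\nu<2$. We then steer the particles along the restricted tensor products of this mixture. The grazing collisions are kept, but are put in detailed balance with the tensor product. They then drop out of the relative entropy estimate, and no uniqueness theory for (\ref{eq: boltzmann}) is needed.

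Several other tools are borrowed. Forward and backward martingales are due to Lyons and Zheng \cite{LZ}. The relative entropy method is Yau's \cite{Yau}, with the mean field cancellation used by Jabin and Wang \cite{JW}. Gaussian smoothing of collision currents appears, for cutoff kernels, in \cite{Erbar,BBBO}. The symmetrisation that reaches $\gamma>-4$ is the one behind Villani's $H$-solutions \cite{Villani}.

Section \ref{sec: preliminaries} collects preliminary facts. Section \ref{sec: approximation} shows that every path of finite cost can be approximated by regular ones, and Section \ref{sec: main} proves the two theorems. Section \ref{sec: final} treats initial data out of equilibrium and lists some questions. Four routine proofs are left to the Appendix.

\section{Preliminaries}\label{sec: preliminaries}
We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $p=\max(\gamma+\nu,0)$. The ball of radius $R$ in $\R^d$ is $B_R$, and $\Ent$ is the relative entropy. We assume $p<2$, except in the proofs of Theorem \ref{thm: sharp} and Lemma \ref{lem: existence}. Subsection \ref{subsec: rotations} does not use this assumption.

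\subsection{The Boltzmann Sphere}
We rely on the following known result. It is \cite[Theorem 2.2]{BBBC} for the reference measure $M_1$.
\begin{theorem}\label{thm: static}
Under $\alpha^N$ the empirical measure satisfies a large deviation principle on $\mathcal{P}$, with speed $N$ and good rate function $H$.
\end{theorem}
Put $H_N(F)=\int F\log F\,d\alpha^N$. The next Lemma is proved in the Appendix.
\begin{lemma}\label{lem: marginals}
Let $F^N$ be symmetric probability densities on $\mathcal{S}^N$ with $H_N(F^N)\leq CN$, and suppose that the laws of their empirical measures converge to $\Pi$. Then
\[\int H\,d\Pi\leq\liminf_{N\to\infty} \frac{H_N(F^N)}{N}.\]
If $\Psi_N\to\Psi$ a.e.\ on $\R^{2d}$ and $|\Psi_N(X)|\leq C\langle X\rangle^p$, then
\[\int\Psi_N(v_1,v_2)F^Nd\alpha^N\longrightarrow\int\mu^{\otimes2}(\Psi)\,\Pi(d\mu).\]
\end{lemma}

\subsection{Collisions as Rotations}\label{subsec: rotations}
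Let $X=(v,v_\ast)$. For $\Omega\in SO(d)$, let $X'=T_\Omega X$ be the pair with the same sum as $X$ and with difference $\Omega z$. The map $T_\Omega$ is orthogonal on $\R^{2d}$, so it commutes with Gaussian convolution. For this reason we label collisions by rotations.

Let $\mathsf{O}$ be the disjoint union of two copies $\mathsf{O}_0,\mathsf{O}_1$ of $SO(d)$, with the following measure $\rho$. On $\mathsf{O}_0$ it is the Haar probability measure. On $\mathsf{O}_1$ it describes the rotation by the angle $2\arcsin y$ in a uniformly chosen oriented plane, where $y\in(0,1)$ has the measure $y^{-1-\nu}dy$. The measure $\rho$ is invariant under inversion.
\begin{lemma}\label{lem: rotations}
For $z\neq0$ the image of $\rho$ under $\Omega\mapsto\Omega z/|z|$ is $b_0(\theta)d\sigma$. The function $b_0\geq1$ is continuous on $(0,\pi]$, and $C^{-1}\leq b/b_0\leq C$.
\end{lemma}
The proof is in the Appendix. A collision is now a point $\xi=(X,\Omega)$ of the open set $\mathcal{X}=\{\Omega z\neq z\}$, which carries the measure $d\xi=dX\rho(d\Omega)$. Compact subsets of $\mathcal{X}$ have finite measure. With $\sigma=\Omega z/|z|$, put
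\[W=\frac{B}{2b_0},\qquad W_N=\frac{\min(B,\Lambda_N)}{2b_0}.\]
The function $W$ is continuous on $\mathcal{X}$ and comparable to $|z|^\gamma$. In the Kac process each \emph{ordered} pair undergoes the collision $\Omega$ at rate $N^{-1}W_N\rho(d\Omega)$.

The reversal $\xi^\ast=(X',\Omega^{-1})$ preserves $d\xi$, $W$, $W_N$, $\theta$, $|z|$ and $|X|$, and changes the sign of $\nb\phi$. A function that changes sign under reversal will be called antisymmetric. We write $F=f\otimes f$, $G=g\otimes g$ and $F'=F(X')$.

The points $v,v',v_\ast,v'_\ast$ form a rectangle, with $|v'-v|=|z|\sin(\theta/2)$. Setting $\varkappa=\min(1,\theta|z|,\theta|z|^2)$, we find that
\begin{equation}\label{eq: kappa}
|\nb\phi|\leq C\|\phi\|_{C^2}\varkappa,\qquad \int W\varkappa^2d\rho\leq C|z|^\gamma\min(|z|^4,|z|^\nu)\leq C\langle z\rangle^p.
\end{equation}
By Taylor's formula, the average of $\nb\phi$ over all $\sigma$ with a given $\theta$ is bounded by $C\|\phi\|_{C^2}\min(1,\theta^2|z|^2)$. Hence, uniformly in the cutoff,
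\begin{equation}\label{eq: drift}
\left|\int W_N\nb\phi\,d\rho\right|\leq C\|\phi\|_{C^2}|z|^\gamma\min(|z|^2,|z|^\nu).
\end{equation}

For a function $u$ on $\R^{2d}$ let $\mathcal{E}(u)=\frac12\int W(u'-u)^2d\xi$, so that $\mathcal{D}(f)=\mathcal{E}(\sqrt F)$. The function $(\sqrt x-\sqrt y)^2$ is convex and $1$-homogeneous. Therefore $F\mapsto\mathcal{E}(\sqrt F)$ is convex and subadditive.
\begin{lemma}\label{lem: form}
We have
\[\mathcal{E}(u)\leq C\int|z|^\gamma\min(|z|^2,|z|^\nu)\left(u^2+|\nabla u|^2\right)dX.\]
In particular $\mathcal{E}(u_1\otimes u_2)\leq C\|u_1\|_\ast^2\|u_2\|_\ast^2$, where
\[\|u\|_\ast^2=\|u\|_\infty^2+\int_{\R^d}\langle v\rangle^p\left(u^2+|\nabla u|^2\right)dv.\]
\end{lemma}
\begin{proof}
Fix $v+v_\ast$ and $|z|$, and integrate over the direction of $z$. Write $\Omega=e^{A}$ with $A$ skew and $\|A\|$ minimal. Differentiating along $T_{e^{sA}}X$ gives
\[\int(u'-u)^2\leq C\min(1,\|A\|^2|z|^2)\int\left(u^2+|\nabla u|^2\right).\]
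Integration against $\rho$ proves the first bound. For the second, the weight is at most $C\langle v\rangle^p\langle v_\ast\rangle^p$ on $|z|\geq1$. On $|z|\leq1$ it is integrable in $z$, and there we bound the factor that is not differentiated by its supremum.
\end{proof}

\subsection{Currents}
A current is a function $J$ on $\mathcal{X}$ with $\int|J|\varkappa\,d\xi<\infty$. Its divergence is defined by $\int\phi\,\dv J\,dv=\int J\,\nb\phi\,d\xi$. For a path $f$ and a time dependent current $J$ put
\[m_f=W\sqrt{FF'},\qquad\Theta(J,m)=\sup_{u\in\R}\left\{Ju-m\Ch(u)\right\},\qquad\mathcal{A}(f,J)=\int_0^T\!\!\int\Theta(J_t,m_{f_t})\,d\xi\,dt.\]
The function $\Theta$ is jointly convex and $1$-homogeneous, hence subadditive. It increases with $|J|$ and decreases with $m$. For $m>0$ the supremum is attained at $u=\arsinh(J/m)$. For $a,c,\lambda>0$ we have
\begin{gather}
\Theta(aJ,cm)\leq\max(a,a^2/c)\,\Theta(J,m),\label{eq: scaling}\\
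\Theta(J,m)\leq|J|\log(1+2|J|/m),\label{eq: log}\\
\lambda|J|\varkappa\leq\Theta(J,m)+e^\lambda m\varkappa^2.\label{eq: young}
\end{gather}
Inequality (\ref{eq: log}) follows from the formula for the maximiser, and (\ref{eq: scaling}) for $a\leq c$ from monotonicity. The remaining claims follow from $\Ch(su)\leq s^2\Ch(u)$ for $0\leq s\leq1$, used with $s=c/a$ and with $s=\varkappa$.
\begin{lemma}\label{lem: current}
If $I(f)<\infty$, there is a time dependent current $J$ with $\mathcal{A}(f,J)\leq\mathcal{R}(f)$ and
\begin{equation}\label{eq: balance}
f_t(\phi)-f_0(\phi)=\int_0^t\!\!\int J_s\nb\phi\,d\xi\,ds,\qquad\phi\in C_b^2(\R^d),\quad t\in[0,T].
\end{equation}
The functions $a_R(t)=\int_{|X|>R}|J_t|\varkappa\,d\xi$ satisfy $a_0\in L^1(0,T)$ and
\begin{equation}\label{eq: tail}
\lim_{R\to\infty}\int_0^Ta_R(t)\log\left(R+a_R(t)\right)dt=0.
\end{equation}
\end{lemma}
\begin{proof}
Since $\sqrt{FF'}\leq(F+F')/2$, reversal and (\ref{eq: kappa}) give
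\begin{equation}\label{eq: mobility}
\int m_{f_t}\varkappa^2\langle X\rangle^{2-p}d\xi\leq C\int F_t\langle X\rangle^2dX\leq C.
\end{equation}
Take increasing finite dimensional spaces $V_k\subset C_c^\infty([0,T]\times\R^d)$ whose union is dense in the $C^2$ norm. The functional that defines $\mathcal{R}(f)$ has a maximiser $\phi_k$ on $V_k$. Indeed, $\Ch$ is superlinear, and $\mathcal{R}(f)<\infty$ forces $\ell_f(\phi)=0$ whenever $m_f\nb\phi=0$ a.e. The Euler--Lagrange equation shows that $J^k=m_f\sinh\nb\phi_k$ satisfies $\ell_f(\phi)=\iint J^k\nb\phi$ on $V_k$, and that $\mathcal{A}(f,J^k)\leq\mathcal{R}(f)$.

By (\ref{eq: young}), (\ref{eq: mobility}) and the Dunford--Pettis theorem, a subsequence of $J^k\varkappa$ converges weakly in $L^1(dt\,d\xi)$ to some $J\varkappa$. Convexity gives $\mathcal{A}(f,J)\leq\mathcal{R}(f)$, and $\ell_f(\phi)=\iint J\nb\phi$ for all test functions. Weak continuity of $f$ and dominated convergence then give (\ref{eq: balance}).

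Using (\ref{eq: young}) with $\lambda=(2-p)\log\langle X\rangle$ we see that $\iint|J|\varkappa\log\langle X\rangle<\infty$. Thus $\log R\int a_R\,dt\to0$. Using it with $\lambda=\log(1+a_0(t))$ we see that $a_0\log(1+a_0)$ is integrable. Thus $\int a_R\log(1+a_R)dt\to0$ by dominated convergence.
\end{proof}

\section{Paths of Finite Cost and their Approximation}\label{sec: approximation}
We begin by describing the paths along which the particles can be steered directly.
\begin{definition}\label{def: regular}
A current is \emph{tame} if $|J|\leq C|z|^2b_0^{-1}\mathbf{1}_{|X|\leq C}$ for some $C$ independent of time. A pair $(g,J)$ is \emph{regular} if $J$ is tame, $g_t=g_0+\int_0^t\dv J_s\,ds$, each $g_t$ is a probability density with $g_t(v)=0$ and $g_t(|v|^2)=d$, and
\[g_t=e^{\psi_t-a|v|^2},\qquad a>0,\qquad\sup_t\|\psi_t\|_{C^2}<\infty.\]
We denote by $I(g,J)$ the expression (\ref{eq: rate}) with $\mathcal{A}(g,J)$ in place of $\mathcal{R}(g)$.
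\end{definition}
Bounded currents with compact support in $\mathcal{X}$ are tame. The goal of this section is the following theorem.
\begin{theorem}\label{thm: approximation}
If $I(f)<\infty$, there are regular pairs $(g^n,J^n)$ such that $g^n_t\to f_t$ in $\mathcal{P}$, uniformly in $t$, and $\limsup_nI(g^n,J^n)\leq I(f)$.
\end{theorem}
Section \ref{sec: main} uses nothing else from this section.

\subsection{Gaussian smoothing}
Let $P_\eps$ denote convolution with $M_{\eps^2}$ on $\R^d$, and with $\Gamma_\eps=M_{\eps^2}\otimes M_{\eps^2}$ on $\R^{2d}$. We write $Y=(u,u_\ast)$ and $w=u-u_\ast$ for the smoothed variables. The weight $|z|^\gamma$ varies too fast on $|z|<\eps$, so that region is treated separately.
\begin{lemma}\label{lem: smoothing current}
Fix $\eta\in(0,1)$. There are functions $\Xi_\eps$ on $\mathcal{X}$, bounded uniformly in $\eps$ and converging pointwise to $(1-\eta)^{-1}$ as $\eps\to0$, with the following property. For every bounded current $J$ with compact support in $\mathcal{X}$ there is a current $J^\eps$, linear in $J$, such that $\dv J^\eps=P_\eps\dv J$ and
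\begin{equation}\label{eq: smoothing}
\int\Theta(J^\eps,m_g)\,d\xi\leq\int\Xi_\eps\,\Theta(J,m_f)\,d\xi\qquad\text{whenever }f\geq0,\ g\geq P_\eps f.
\end{equation}
The current $J^\eps$ vanishes for $\Omega$ outside a set of finite measure. If $\eps<1/4$, then $J^\eps$ and its derivatives in $Y$ are $O(e^{-4|Y|^2})$.
\end{lemma}
\begin{proof}
We can write $\Gamma_\eps(Y-X)=\Gamma^0(X,Y)e^{w\cdot z/2\eps^2}$, where
\[\Gamma^0(X,Y)=(2\pi\eps^2)^{-d}\exp\left(-\frac{|u+u_\ast-v-v_\ast|^2+|w|^2+|z|^2}{4\eps^2}\right)\]
is unchanged when $z$ or $w$ is rotated. Define $J^\eps=J^1+\mathbf{1}_{\Omega\in\mathsf{O}_0}S(Y)$ by
\[J^1(Y,\Omega)=\int_{|z|\geq\eps}\Gamma_\eps(Y-X)J(X,\Omega)\,dX,\]
\[S(Y)=\int_{|z|<\eps}J(X,\Omega)\,\Gamma^0(X,Y)\left(\cosh\frac{w\cdot z}{2\eps^2}-\cosh\frac{w\cdot\Omega z}{2\eps^2}\right)d\xi.\]
The statements on support and decay follow from these formulas.

As $T_\Omega$ commutes with $P_\eps$, we have $\int J^1\nb\phi=\int_{|z|\geq\eps}J\,\nb P_\eps\phi$. The average of $S$ over the directions of $w$ is zero, and $\phi(u)+\phi(u_\ast)$ is even in $w$. Therefore
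\[\int_{\Omega\in\mathsf{O}_0}S\,\nb\phi=-\int S(Y)\left(\phi(u)+\phi(u_\ast)\right)dY=\int_{|z|<\eps}J\,\nb P_\eps\phi.\]
This proves that $\dv J^\eps=P_\eps\dv J$.

By subadditivity it is enough to estimate $\Theta(J^1,(1-\eta)m_g)$ and $\Theta(S,\eta m_g)$. The Cauchy--Schwarz inequality gives $\sqrt{GG'}\geq P_\eps\sqrt{FF'}$ for each $\Omega$. Jensen's inequality and (\ref{eq: scaling}) then give
\[\int\Theta(J^1,(1-\eta)m_g)\leq\frac1{1-\eta}\int_{|z|\geq\eps}Z_\eps\,\Theta(J,m_f),\]
where
\[Z_\eps(X,\Omega)=\int\Gamma_\eps(Y-X)\max\left(1,\frac{W(X,\Omega)}{W(Y,\Omega)}\right)dY.\]
The quotient is at most $C(|z|/|w|)^\gamma$. Since $\gamma<2\leq d$, it is bounded in $L^q(\Gamma_\eps(Y-X)dY)$ for some $q>1$, uniformly on $|z|\geq\eps$. Thus $Z_\eps\leq C$ there, and $Z_\eps\to1$ on $\mathcal{X}$ by the continuity of $W$.

For $|z|<\eps$ put $k=\theta|z|^2/(\pi\eps^2)\leq1$ and $r=|w|/\eps$. The mean value theorem gives
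\[|S(Y)|\leq r^2e^r\int_{|z|<\eps}\Gamma^0\,k\,|J|\,d\xi.\]
Since $\gamma>-4$, we have $\int Wk^2d\rho\leq C\eps^{-4}|z|^{\gamma+4}\leq C\eps^\gamma$. Also $\Gamma^0(X,Y)\leq e^r\Gamma_\eps(Y'-X)$ for every rotation $Y'$ of $Y$, including $Y$ itself. Hence, using reversal,
\[\int_{|z|<\eps}\Gamma^0k^2m_f\,d\xi\leq C\eps^\gamma\int_{|z|<\eps}\Gamma^0F\,dX\leq C\eps^\gamma e^r\min\left(G(Y),G(Y')\right)\leq Cr^{-\gamma}e^rm_g.\]
Jensen's inequality and (\ref{eq: scaling}) now yield
\begin{align*}
\Theta(S,\eta m_g)&\leq\int_{|z|<\eps}\Gamma^0\,\Theta\left(r^2e^rkJ,\ C^{-1}\eta r^\gamma e^{-r}k^2m_f\right)d\xi\\
&\leq\frac C\eta\left(r^2e^r+r^{4-\gamma}e^{3r}\right)\int_{|z|<\eps}\Gamma^0\,\Theta(J,m_f)\,d\xi.
\end{align*}
The integral of this over $Y$ and $\mathsf{O}_0$ is at most $C\eta^{-1}\int_{|z|<\eps}\Theta(J,m_f)$. We take
\[\Xi_\eps=(1-\eta)^{-1}Z_\eps\mathbf{1}_{|z|\geq\eps}+C\eta^{-1}\mathbf{1}_{|z|<\eps}.\qedhere\]
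\end{proof}

\begin{lemma}\label{lem: smoothing dissipation}
If $I(f)<\infty$, then $\int_0^T\mathcal{D}(P_\eps f_t)dt\to\int_0^T\mathcal{D}(f_t)dt$ as $\eps\to0$.
\end{lemma}
\begin{proof}
Let $E_\eps=\{|z|\geq\eps\}$ if $\gamma>0$, and $E_\eps=\R^{2d}$ if $\gamma\leq0$. Since $\gamma>-d$, we have $P_\eps(|z|^\gamma)\leq C|z|^\gamma$ on $E_\eps$. The operators $U\mapsto P_\eps(\mathbf{1}_{E_\eps}U)$ are therefore uniformly bounded on $L^1(W\,d\xi\,dt)$. They converge to the identity on continuous functions with compact support, and hence on the whole space.

Put $G=P_\eps F$ and $G_0=P_\eps(F\mathbf{1}_{E_\eps^c})$. By convexity,
\[\left(\sqrt{G'}-\sqrt G\right)^2\leq P_\eps\left(\mathbf{1}_{E_\eps}\left(\sqrt{F'}-\sqrt F\right)^2\right)+\left(\sqrt{G_0'}-\sqrt{G_0}\right)^2.\]
The last term is present only when $\gamma>0$. In that case convexity, scaling and Lemma \ref{lem: form} give
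\[\mathcal{E}(\sqrt{G_0})\leq\sup_{|z|<\eps}\mathcal{E}\left(\sqrt{\Gamma_\eps(\cdot-X)}\right)\leq C\eps^\gamma.\]
So the right hand side of the convexity bound converges to $(\sqrt{F'}-\sqrt F)^2$ in $L^1(W\,d\xi\,dt)$, and the left hand side converges to it a.e. The generalised dominated convergence theorem finishes the proof.
\end{proof}

\subsection{Sources as divergences}
Any source that respects the conservation laws can be produced by collisions, and the number of collisions needed is proportional to its size.
\begin{lemma}\label{lem: inverse}
Let $s$ be bounded, supported in $B_\varrho$, and orthogonal to $1$, $v$ and $|v|^2$. There is a current $j$, linear in $s$ and supported on collisions with all four velocities in $B_\varrho$, such that
\[\dv j=s,\qquad\int|j|\,d\xi\leq C_d\|s\|_1,\qquad|j|\leq C_d\,\varrho^{-d-2}|z|^2b_0^{-1}\|s\|_\infty.\]
\end{lemma}
\begin{proof}
By scaling we may take $\varrho=1$. Let $Q$ be the set of collisions with all four velocities in $B_1$. We look for $j=\mathbf{1}_Q|z|^2b_0^{-1}\nb\varphi$. By Lemma \ref{lem: rotations}, $\dv j=L\varphi$, where
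\[L\varphi=-4\int\mathbf{1}_Q|z|^2\nb\varphi\,dv_\ast d\sigma=n\varphi-K\varphi,\qquad n(v)=4\int\mathbf{1}_Q|z|^2dv_\ast d\sigma.\]
The operator $L$ is self-adjoint on $L^2(B_1)$, with quadratic form $\int_Q|z|^2(\nb\varphi)^2dX\,d\sigma$.

The function $n$ is bounded below on $B_1$. Indeed, if only the other three velocities are required to lie in $B_1$, its formula defines a lower semicontinuous function on the closed ball. Taking $v_\ast$ near $0$ shows that this function is positive.

The operator $K$ has a kernel bounded by $C|v-v'|^{1-d}$. To see this, write $\sigma=\hat z-2(\hat z\cdot\omega)\omega$ with $\hat z=z/|z|$, so that $d\sigma=C|\hat z\cdot\omega|^{d-2}d\omega$. Then $v'=v+r\omega$ and $v_\ast=v'+y$ with $y\perp\omega$, and $dv_\ast=dr\,dy$. This bounds the term with $\varphi'$. The term with $\varphi'_\ast$ is equal to it, and the term with $\varphi_\ast$ has a bounded kernel. Consequently $K$ is compact on $L^2$ and bounded on $L^\infty$, and some power of $n^{-1}K$ maps $L^2$ to $L^\infty$.

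Suppose $L\varphi=0$. After mollification, $\varphi$ is a smooth function on a slightly smaller ball, and its alternating sum over every rectangle vanishes. Thus $\nabla^2\varphi(x,y)=0$ for $x\perp y$, which means that $\nabla^2\varphi=c(v)\mathrm{Id}$. For $i\neq l$ we get $\partial_ic=\partial_l(\partial_i\partial_l\varphi)=0$. Hence the kernel of $L$ is spanned by $1$, $v$ and $|v|^2$.

By the Fredholm alternative $L$ has a bounded inverse on the orthogonal complement of its kernel. Extend this inverse by zero on the kernel. Iterating $\varphi=n^{-1}L\varphi+n^{-1}K\varphi$ shows that it is bounded on $L^\infty$. Being symmetric, it is also bounded in the $L^1$ norm. We take $\varphi=L^{-1}s$.
\end{proof}

\subsection{The proof of the approximation theorem}
\begin{proof}[Proof of Theorem \ref{thm: approximation}]
Let $J$ be the current of Lemma \ref{lem: current}. Fix $\eta\in(0,\frac12)$ and $\eps\in(0,\frac14)$, and put $g=P_\eps f$. We first let $R\to\infty$. Constants may depend on $f$, $\eta$ and $\eps$, but not on $R$ or $t$. Fix a smooth function $\chi_1:[0,\infty)\to[0,1]$ that equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$, and let $\chi(v)=\chi_1(|v|/R)$.

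\emph{Step 1: the cold part.} For any current $j$ we have $P_\eps\dv j(v)=\int j\,\nb[M_{\eps^2}(v-\cdot)]\,d\xi$. By (\ref{eq: kappa}),
\begin{equation}\label{eq: source}
\|P_\eps\dv j\|_1+\|P_\eps\dv j\|_{C^2}\leq C\int|j|\varkappa\,d\xi.
\end{equation}
If $j$ vanishes for $|X|>R$, then $P_\eps\dv j$ and its first two derivatives are bounded by $Ce^{-|v|^2}\int|j|\varkappa$ on $|v|\geq2R$. By (\ref{eq: balance}) we can write $g=u+k$, with
\[u_t=\int_0^tP_\eps\dv\left(J_s\mathbf{1}_{|X|\leq R}\right)ds,\qquad k_t=g_0+\int_0^tP_\eps\dv\left(J_s\mathbf{1}_{|X|>R}\right)ds.\]

Let $J_{(n)}$ be $J$ restricted to $\{|J|\leq n\}$ and to the $n$-th set of a compact exhaustion of $\mathcal{X}$. Define
\[\tilde J=\chi_1(|Y|/l)\,\mathbf{1}_{\{|w|\geq1/l,\ \theta\geq1/l\}}\left(J_{(n)}\mathbf{1}_{|X|\leq R}\right)^\eps,\]
\[\tilde u_t=\int_0^t\dv\tilde J_s\,ds,\qquad\tilde k_t=g_0+\int_0^tP_\eps\dv\left(J_{(n),s}\mathbf{1}_{|X|>R}\right)ds.\]
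The current $\tilde J$ is tame. We claim that, when $l\to\infty$ and then $n\to\infty$, we have $\tilde u\to u$ and $\chi^2\tilde k\to\chi^2k$, uniformly in $t$, in the norm
\[\|u\|_\sharp=\sup_ve^{|v|^2}\left(|u|+|\nabla u|+|\nabla^2u|\right).\]
For the limit in $l$, note that $\dv$ commutes with the simultaneous translation of both velocities, which does not change $w$ or $\theta$. So derivatives never fall on the indicator, and the decay in Lemma \ref{lem: smoothing current} allows dominated convergence. The limit in $n$ follows from (\ref{eq: source}) and the bound after it.

Choose $n$ and $l$ so that both errors are below $e^{-R^2}$. The function $\tilde u_t+\chi^2\tilde k_t$ is supported in a ball independent of $t$, and
\begin{equation}\label{eq: cold}
\tilde u_t+\chi^2\tilde k_t=\chi^2g_t+e_t,\qquad|e_t|+|\nabla e_t|+|\nabla^2e_t|\leq Ce^{-R^2-|v|^2/2}.
\end{equation}
Here $e$ is the sum of the two errors and of $(1-\chi^2)u$.

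\emph{Step 2: the hot part.} Let $L_0=1+4d^2/\eta$. We look for $\beta_t(v)=R^{-d-2}\tilde\beta_t(v/R)$ such that $\chi^2g_t+e_t+\beta_t$ has mass $1+L_0R^{-2}$, momentum $0$ and second moment $d(1+\eps^2)+\eta$. Recall that $g_t$ is centred and that $g_t(|v|^2)\leq d(1+\eps^2)$. By Chebyshev's inequality, for large $R$ the mass, momentum and second moment required of $\tilde\beta_t$ satisfy
\[L_0-1\leq\mathsf{m}_t\leq L_0+d,\qquad|\mathsf{p}_t|\leq d,\qquad\eta/2\leq\mathsf{e}_t\leq2d.\]
In particular $\mathsf{e}_t-|\mathsf{p}_t|^2/\mathsf{m}_t\geq\eta/4$. Fix a radial $\omega\in C_c^\infty(\R^d)$ with $\int\omega^2=\int|x|^2\omega^2=1$, and take
\[\tilde\beta_t(x)=\frac{\mathsf{m}_t}{r_t^d}\,\omega^2\left(\frac{x-\mathsf{p}_t/\mathsf{m}_t}{r_t}\right),\qquad r_t^2=\frac{\mathsf{e}_t-|\mathsf{p}_t|^2/\mathsf{m}_t}{\mathsf{m}_t}.\]
This depends smoothly on $(\mathsf{m}_t,\mathsf{p}_t,\mathsf{e}_t)$, which stays in a compact set independent of $R$. So $\beta_t$ is supported in $B_{AR}$ for a constant $A>3$.

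We add the hot Maxwellian $h=\eta R^{-2}M_{R^2}$ and set
\[g^R_t=\tilde u_t+\chi^2\tilde k_t+\beta_t+h=\chi^2g_t+\left(\beta_t+h+e_t\right).\]
For large $R$, (\ref{eq: cold}) gives $|e_t|+|\nabla e_t|\leq h/2$. Also $P_\eps(f_t\mathbf{1}_{B_R})\leq Ce^{-2|v|^2}\leq h/2$ on $|v|\geq2R$. Therefore
\begin{equation}\label{eq: domination}
g^R_t\geq\chi^2g_t+h/2\geq P_\eps(f_t\mathbf{1}_{B_R}).
\end{equation}
As $g^R_t=h$ outside a ball independent of $t$, the function $\log g^R_t+|v|^2/2R^2$ is bounded in $C^2$, uniformly in $t$.

\emph{Step 3: the current.} We have $\partial_tg^R=\dv\tilde J+s$, where $s=\chi^2\partial_t\tilde k+\partial_t\beta$. The mass, momentum and energy of $g^R$ are constant, and those of $\tilde u$ vanish. Hence $s_t$ is orthogonal to $1$, $v$ and $|v|^2$.

By (\ref{eq: source}), the $L^1$ and $L^\infty$ norms of $\chi^2\partial_t\tilde k$ are at most $Ca_R(t)$. This function is supported in $\overline{B}_{3R}$, so $(\mathsf{m}_t,\mathsf{p}_t,\mathsf{e}_t)$ moves at speed at most $CR^2a_R(t)$. It follows that
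\[\|s_t\|_1+\|s_t\|_\infty\leq Ca_R(t).\]
The same bound holds with $J_{(n)}$ in place of $J$ in the definition of $a_R$, so $s$ is bounded in time for fixed $R$. Lemma \ref{lem: inverse}, with $\varrho=AR$, gives a tame current $j$ with $\dv j=s$.

On the support of $j$ we have $m_{g^R}\geq C^{-1}R^{-2d-4}|z|^\gamma$, by (\ref{eq: domination}). Since $\gamma<2$, this gives $|j_t|/m_{g^R_t}\leq CR^Ca_R(t)$. By (\ref{eq: log}) and (\ref{eq: tail}),
\[\int_0^T\!\!\int\Theta(j,\eta m_{g^R})\leq C\int_0^Ta_R\log(R+a_R)\,dt\longrightarrow0.\]
To estimate $\tilde J$ we apply (\ref{eq: smoothing}) to $f\mathbf{1}_{B_R}$ and $g^R$. This is allowed by (\ref{eq: domination}), and $m_{f\mathbf{1}_{B_R}}=m_f$ a.e.\ on $|X|\leq R$. Splitting $m_{g^R}$ in the proportions $1-\eta$ and $\eta$, and using (\ref{eq: scaling}), we conclude that
\begin{equation}\label{eq: action limit}
\limsup_{R\to\infty}\mathcal{A}(g^R,\tilde J+j)\leq\frac1{1-\eta}\int_0^T\!\!\int\Xi_\eps\,\Theta(J,m_f)\,d\xi\,dt.
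\end{equation}

\emph{Step 4: dissipation and entropy.} The hot part $\hat\beta=\beta+h+e$ has mass $O(R^{-2})$ and lives at speeds of order $R$. Its explicit form gives
\[\Big\|\sqrt{\hat\beta_t}\Big\|_\ast^2\leq CR^{p-2}\longrightarrow0.\]
By the Cauchy--Schwarz inequality $|\nabla\sqrt{g_t}|^2\leq f_t\ast|\nabla\sqrt{M_{\eps^2}}|^2$, and $g_t$ is bounded and vanishes at infinity. Hence $\|\sqrt{g_t}\|_\ast\leq C$ and $\|(1-\chi)\sqrt{g_t}\|_\ast\to0$. We expand $g^R\otimes g^R$ into four terms. Subadditivity and Lemma \ref{lem: form} give
\[\mathcal{D}(g^R_t)\leq\mathcal{E}\left(\chi\sqrt{g_t}\otimes\chi\sqrt{g_t}\right)+CR^{p-2}.\]
By the same Lemma, the right hand side is bounded and converges to $\mathcal{D}(g_t)$. Thus
\begin{equation}\label{eq: dissipation limit}
\limsup_{R\to\infty}\int_0^T\mathcal{D}(g^R_t)\,dt\leq\int_0^T\mathcal{D}(P_\eps f_t)\,dt.
\end{equation}
Next, $g^R_t\to g_t$ in $L^1\cap L^\infty$, uniformly in $t$ and with bounded second moments. Therefore
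\begin{equation}\label{eq: entropy limit}
\lim_{R\to\infty}\int g^R_t\log g^R_t=\int g_t\log g_t\leq\int f_t\log f_t,\qquad t=0,T.
\end{equation}

\emph{Step 5: normalisation.} The function $g^R_t$ has mass $c=1+O(R^{-2})$, momentum $0$ and second moment $d(1+\eps^2)+(d+1)\eta$. Replace it by $c^{-1}\lambda^dg^R_t(\lambda v)$, where $\lambda$ makes the second moment equal to $d$, and transform $\tilde J+j$ accordingly. The result is a regular pair. The operation multiplies $\mathcal{D}$ by $c^{-2}\lambda^{-\gamma}$. By (\ref{eq: scaling}) it multiplies $\mathcal{A}$ by at most $\max(c^{-1},\lambda^\gamma)$. It changes the entropy by $d\log\lambda+o(1)$.

Now let $R\to\infty$, then $\eps\to0$, and then $\eta\to0$. We have $c\to1$ and $\lambda\to1$, and the paths converge to $f$ uniformly in $t$. By (\ref{eq: action limit})--(\ref{eq: entropy limit}), Lemma \ref{lem: smoothing dissipation} and the bounded convergence of $\Xi_\eps$, the upper limit of the costs is at most $I(f)$. A diagonal sequence has the required properties.
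\end{proof}

\section{The main result}\label{sec: main}
We may assume that all the cutoffs are finite. Indeed, if $\Lambda_N=\infty$, there are arbitrarily large finite cutoffs for which the law of $\mu^N$ is within Prokhorov distance $e^{-N^2}$ of the given one. The two sequences of laws are then exponentially equivalent, and have the same large deviations \cite[Theorem 4.2.13]{DZ}.

We record each collision with its time and its label $\xi$. Every $T_\Omega$ preserves $\alpha^N$, and $W_N(\xi^\ast)=W_N(\xi)$. So the process is stationary, and its law is unchanged when time is reversed and each $\xi$ is replaced by $\xi^\ast$. For a bounded function $A_t(\xi)$, the variable
\[\mathsf{M}(A)=\exp\Big(\sum_{\text{collisions}}A_t(\xi)-\frac1N\sum_{i\neq j}\int_0^T\!\!\int\left[W_N\left(e^{A_t}-1\right)\right](v_i(t),v_j(t),\Omega)\,\rho(d\Omega)\,dt\Big)\]
has conditional mean $1$ given the configuration at time $0$. Let $\mathsf{M}^\ast(A)$ be the same expression with $A_t(\xi^\ast)$ in the first sum. By reversibility it has conditional mean $1$ given the configuration at time $T$.

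The proof of Theorem \ref{thm: main} consists of a tightness Lemma and one theorem for each bound.
\begin{lemma}\label{lem: tightness}
For $\phi\in C_b^2(\R^d)$ and $\eta>0$,
\begin{equation}\label{eq: modulus}
\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\log\PP\Big(\sup_{|t-s|\leq\delta}\left|\mu^N_t(\phi)-\mu^N_s(\phi)\right|>\eta\Big)=-\infty.
\end{equation}
Consequently $\mu^N$ is exponentially tight.
\end{lemma}
\begin{proof}
Let $\mathcal{M}$ be the martingale part of $\mu^N_t(\phi)$, and $\mathcal{M}^\ast$ that of the reversed process. The two drifts cancel, so that away from jump times
\[2\left(\mu^N_t(\phi)-\mu^N_s(\phi)\right)=\left(\mathcal{M}_t-\mathcal{M}_s\right)-\left(\mathcal{M}^\ast_{T-s}-\mathcal{M}^\ast_{T-t}\right).\]
By (\ref{eq: kappa}), $\int W_N(e^{\pm\lambda\nb\phi}-1\mp\lambda\nb\phi)d\rho\leq C_\lambda\langle z\rangle^p$. As $p<2$ and the energy is fixed, $\exp(\pm\lambda N\mathcal{M}_t-C'_\lambda Nt)$ is a supermartingale for some $C'_\lambda$. The maximal inequality gives
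\[\PP\Big(\sup_{s\leq t\leq s+\delta}|\mathcal{M}_t-\mathcal{M}_s|>\eta\Big)\leq2e^{-N(\lambda\eta-C'_\lambda\delta)},\]
and likewise for $\mathcal{M}^\ast$. We cover $[0,T]$ by intervals of length $\delta$, let $\delta\to0$, and then let $\lambda\to\infty$. This proves (\ref{eq: modulus}). Since $\mathcal{P}$ is compact, (\ref{eq: modulus}) is the standard criterion for exponential tightness (see \cite[Chapter 4]{FK}).
\end{proof}

\begin{theorem}\label{thm: upper}
For every $f\in D([0,T];\mathcal{P})$, with $\mathcal{O}$ ranging over the neighbourhoods of $f$,
\[\inf_{\mathcal{O}}\limsup_{N\to\infty}\frac1N\log\PP(\mu^N\in\mathcal{O})\leq-I(f).\]
\end{theorem}
\begin{proof}
Call the left hand side $-\underline{I}$. The jumps of $\mu^N$ are of size $O(1/N)$, so $\underline{I}=\infty$ if $f$ is discontinuous. If $f$ is continuous, stationarity and Theorem \ref{thm: static} give $\underline{I}\geq H(f_t)$ for all $t$. We may therefore assume that $f$ is a continuous path of densities.

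Let $\phi\in C_c^\infty([0,T]\times\R^d)$, and let $U\in C_c([0,T]\times\mathcal{X})$ be antisymmetric. The sum of $\nb\phi_t$ over all collisions equals $N\ell_{\mu^N}(\phi)$. For large $N$ we have $W_N=W$ on the support of $U$, while $W_N\leq W$ everywhere. Hence
\begin{equation}\label{eq: two martingales}
\sqrt{\mathsf{M}(U+\nb\phi)\,\mathsf{M}^\ast(U-\nb\phi)}\geq\exp N\Big(\ell_{\mu^N}(\phi)-\int_0^T(\mu^N_t)^{\otimes2}(V_t)\,dt\Big),
\end{equation}
where
\[V_t(X)=\int W\left(e^{U_t}\cosh\nb\phi_t-1\right)d\rho.\]
By (\ref{eq: kappa}) the function $V$ is continuous, vanishes at $z=0$, and is $O(\langle z\rangle^p)$. The bracket in (\ref{eq: two martingales}) is thus a continuous function of the path.

Let $\mathcal{O}_0$ and $\mathcal{O}_T$ be the closures of the projections of $\mathcal{O}$ at times $0$ and $T$. By the Cauchy--Schwarz inequality, the expectation of the left hand side of (\ref{eq: two martingales}) on the event $\{\mu^N\in\mathcal{O}\}$ is at most
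\[\PP(\mu^N_0\in\mathcal{O}_0)^{1/2}\,\PP(\mu^N_T\in\mathcal{O}_T)^{1/2}.\]
We shrink $\mathcal{O}$, apply Theorem \ref{thm: static}, and symmetrise under reversal. This gives
\begin{multline*}
\underline{I}\geq\frac{H(f_0)+H(f_T)}2+\ell_f(\phi)\\
-\int_0^T\!\!\int W\left(\frac{Fe^U+F'e^{-U}}2\cosh\nb\phi-\frac{F+F'}2\right)d\xi\,dt.
\end{multline*}
By dominated convergence the same holds for all bounded measurable antisymmetric $U$ with compact support. Take $U=\frac12\log(F'/F)$, truncated at $\pm n$ and restricted to the $n$-th set of a reversal invariant compact exhaustion of $\mathcal{X}$. We put $U=0$ where $F=F'=0$. The integrand is bounded above by the integrable function $\frac12W(F+F')\Ch(\nb\phi)$. As $n\to\infty$ it decreases to
\[m_f\,\Ch(\nb\phi)-\tfrac12W\left(\sqrt{F'}-\sqrt F\right)^2.\]
Monotone convergence, followed by the supremum over $\phi$, gives $\underline{I}\geq I(f)$.
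\end{proof}

\begin{theorem}\label{thm: lower}
If $(g,J)$ is regular and $\mathcal{O}$ is a neighbourhood of $g$, then
\[\liminf_{N\to\infty}\frac1N\log\PP(\mu^N\in\mathcal{O})\geq-I(g,J).\]
\end{theorem}
\begin{proof}
By averaging we may assume that $J$ is antisymmetric, and invariant under the exchange of $v$ and $v_\ast$. This keeps $J$ tame, preserves $\dv J$, and does not increase $\mathcal{A}$. Define
\[\zeta^N=\arsinh\frac{J}{W_N\sqrt{GG'}},\qquad K^N=\exp\left(\zeta^N+\tfrac12\nb\psi\right),\]
and define $\zeta$ and $K$ in the same way with $W$. Since $J$ is tame and $\gamma<2$, these functions are bounded uniformly in $N$. As $\nb|v|^2=0$, the function $q=GW_NK^N$ equals $W_N\sqrt{GG'}e^{\zeta^N}$. Therefore
\begin{equation}\label{eq: net}
q(\xi)-q(\xi^\ast)=2J(\xi).
\end{equation}
The singular kernel has disappeared from this identity.

Let $\tilde\PP$ be the law of the process with $W_N$ replaced by $W_NK^N$, started from the restricted tensor product of $g_0$. Its initial density is $\mathsf{G}_0/\mathcal{Z}_N$, where
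\[\mathsf{G}_t=\exp\sum_i\psi_t(v_i),\qquad\mathcal{Z}_N=\int\mathsf{G}_0\,d\alpha^N.\]
Let $F^N_t$ be its density at time $t$, and $\tilde L_t$ its generator.

\emph{Step 1: convergence at fixed times.} Put $c_\ast=\frac d2\log(2\pi e)-ad$. For $\mu\in\mathcal{P}$,
\begin{equation}\label{eq: relative}
H(\mu)-\mu(\psi_t)-c_\ast=\Ent(\mu|g_t)+a\left(d-\mu(|v|^2)\right)\geq\Ent(\mu|g_t),
\end{equation}
and all terms vanish at $\mu=g_t$. Let
\[h_N(t)=\frac1NH_N(F^N_t)-\tilde\EE\,\psi_t(v_1(t))-c_\ast.\]
Varadhan's lemma and (\ref{eq: relative}) give $N^{-1}\log\mathcal{Z}_N\to-c_\ast$, that is, $h_N(0)\to0$.

For fixed $N$ the rates are bounded and $F^N_t$ is bounded above and below, so we may differentiate. The inequality $\log x\leq x-1$ gives Yau's bound
\[Nh_N'(t)\leq\int\frac{\tilde L_t^\ast\mathsf{G}_t-\partial_t\mathsf{G}_t}{\mathsf{G}_t}\,F^N_t\,d\alpha^N,\]
where the adjoint is taken in $L^2(\alpha^N)$. By (\ref{eq: net}),
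\[\frac{\tilde L_t^\ast\mathsf{G}_t}{\mathsf{G}_t}=\frac1N\sum_{i\neq j}A_t(v_i,v_j),\qquad A_t=-\frac2{G_t}\int J_t\,d\rho.\]
The function $A$ is bounded and symmetric. The equation $\partial_tg=\dv J$ reads $\partial_t\psi(v)=2\int A(v,v_\ast)g(v_\ast)dv_\ast$. Hence
\begin{equation}\label{eq: gronwall}
h_N(t)\leq h_N(0)+\int_0^t\tilde\EE\,\Psi_s(v_1(s),v_2(s))\,ds+\frac CN,
\end{equation}
where $\Psi=A-\frac12\partial_t\psi(v)-\frac12\partial_t\psi(v_\ast)$. The function $\Psi_s$ is bounded, and its integral against $g_s$ in either variable is zero. For a density $\mu$, Pinsker's inequality gives
\[\mu^{\otimes2}(\Psi_s)=(\mu-g_s)^{\otimes2}(\Psi_s)\leq2\|\Psi\|_\infty\Ent(\mu|g_s).\]

By (\ref{eq: gronwall}) we have $H_N(F^N_t)\leq CN$, so Lemma \ref{lem: marginals} applies. Let $\bar h=\limsup_Nh_N$. By (\ref{eq: relative}), every limit point $\Pi$ of the law of $\mu^N_s$ satisfies $\int\Ent(\mu|g_s)\Pi(d\mu)\leq\bar h(s)$. It follows that $\bar h\geq0$ and that $\limsup_N\tilde\EE\Psi_s\leq C\bar h(s)$. Fatou's lemma in (\ref{eq: gronwall}) gives $\bar h(t)\leq C\int_0^t\bar h$, and so $\bar h=0$. Therefore, for every $t$,
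\[\mu^N_t\to g_t\ \text{ in $\tilde\PP$-probability},\qquad N^{-1}H_N(F^N_t)\to H(g_t).\]

\emph{Step 2: the cost.} Let $\tau(k)=k\log k-k+1$. Girsanov's formula gives
\[\frac1N\Ent(\tilde\PP|\PP)=\frac{H_N(F_0^N)}N+\frac{N-1}N\int_0^T\tilde\EE\int\left[W_N\tau(K^N_t)\right](v_1(t),v_2(t),\Omega)\,\rho(d\Omega)\,dt.\]
We have $W_N\tau(K^N)\leq C(|J|+W\varkappa^2)$, and $W_N\tau(K^N)\to W\tau(K)$ pointwise. By (\ref{eq: kappa}), Lemma \ref{lem: marginals} and Step 1,
\[\frac1N\Ent(\tilde\PP|\PP)\longrightarrow H(g_0)+\int_0^T\!\!\int GW\tau(K)\,d\xi\,dt.\]
The average of the values of $GW\tau(K)$ at $\xi$ and at $\xi^\ast$ is
\[\left(J\zeta-m_g\Ch(\zeta)\right)+\tfrac12W\left(\sqrt{G'}-\sqrt G\right)^2+\tfrac12J\,\nb\psi.\]
The first term is $\Theta(J,m_g)$, and the second integrates to $\mathcal{D}(g_t)$. For the third,
\[\int J_t\nb\psi_t\,d\xi=\int\psi_t\,\partial_tg_t\,dv=\frac d{dt}H(g_t).\]
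The limit of $N^{-1}\Ent(\tilde\PP|\PP)$ is thus $I(g,J)$.

\emph{Step 3: conclusion.} For any event $E$ we have
\[\tilde\PP(E)\log\frac1{\PP(E)}\leq\Ent(\tilde\PP|\PP)+\log2.\]
Applied to the events in (\ref{eq: modulus}), this shows that their $\tilde\PP$-probabilities vanish as $N\to\infty$ and then $\delta\to0$. Together with Step 1, it follows that $\tilde\PP(\mu^N\in\mathcal{O})\to1$. The same inequality for $E=\{\mu^N\in\mathcal{O}\}$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Theorems \ref{thm: approximation} and \ref{thm: lower}, every open neighbourhood $\mathcal{O}$ of a path $f$ satisfies $\liminf N^{-1}\log\PP(\mu^N\in\mathcal{O})\geq-I(f)$. This matches Theorem \ref{thm: upper}. Matching local bounds imply that $I$ is lower semicontinuous and that the weak large deviation principle holds \cite[Theorem 4.1.11]{DZ}. Exponential tightness then gives the upper bound for all closed sets and the compactness of the sublevel sets \cite[Lemma 1.2.18]{DZ}.
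\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: sharp}]
Now $p=\gamma+\nu\geq2$, and so $\gamma>0$. We show that the particles holding the missing energy heat the others at a rate that does not vanish. Let $\varphi(v)=e^{-|v|^2}$ and
\[\mathcal{L}(v,v_\ast)=\lim_{\Lambda\to\infty}\frac12\int\min(B,\Lambda)\,\nb\varphi\,d\sigma.\]
By the estimate leading to (\ref{eq: drift}), the limit is locally uniform, and $\mathcal{L}$ is continuous with $|\mathcal{L}|\leq C\langle z\rangle^p$. It is symmetric, and reversal gives $M_{1/2}^{\otimes2}(\mathcal{L})=0$. We take the finite cutoffs $\Lambda_N$ so large that, for $|X|^2\leq dN$ and $0<\lambda\leq1$,
\begin{equation}\label{eq: V sharp}
V^N:=\int W_N\left(e^{\lambda\nb\varphi}-1\right)d\rho\leq\lambda\mathcal{L}+C\lambda^2\langle z\rangle^p+\frac1N.
\end{equation}

Let $|v|\to\infty$ with $v_\ast$ bounded, and substitute $\theta=2r/|v|$. For fixed $r$ the terms $\varphi(v)$ and $\varphi(v')$ tend to zero. The vector $v'_\ast-v_\ast$ approaches $re$, where $e$ is uniformly distributed among the unit vectors orthogonal to $v$. The average of $\nb\varphi$ at fixed $\theta$ is $O(\min(1,r^2))$. By dominated convergence, locally uniformly in $v_\ast$,
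\[\begin{gathered}
|v|^{-p}\mathcal{L}(v,v_\ast)=\Phi_v(v_\ast)+o(1),\\
\Phi_v(v_\ast)=\int_0^\infty n_v(r)\,\EE_e\left[\varphi(v_\ast+re)-\varphi(v_\ast)\right]\frac{dr}{r^{1+\nu}}.
\end{gathered}\]
Here $0\leq n_v\leq C$, and $n_v\geq C^{-1}$ on $(0,1)$, by (\ref{eq: kernel}). The functions $\Phi_v$ are uniformly bounded and uniformly Lipschitz. Since $M_{1/2}\ast\varphi$ is radial and strictly decreasing, there is $c_0>0$ with $M_{1/2}(\Phi_v)\leq-2c_0$ for all large $|v|$.

Given $\eps>0$, choose $R_0$ with $M_{1/2}(B_{R_0}^c)<\eps$. Then choose $R>R_0+1$ so large that the error $o(1)$ is below $\eps$ for $|v|\geq R$ and $|v_\ast|\leq R_0$, and that $|M_{1/2}^{\otimes2}(\mathcal{L}\mathbf{1}_{B_R\times B_R})|<\eps$. Let $\mu$ be an empirical measure in a sufficiently small neighbourhood of $M_{1/2}$, and put $m=\mu(|v|^p\mathbf{1}_{B_R^c})$. The second moment of $\mu$ is $d$, while that of $M_{1/2}$ is $d/2$. Since $p\geq2$, we get
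\[m\geq d/4,\qquad\mu(\langle v\rangle^p)\leq Cm.\]

We split $\mu^{\otimes2}(\mathcal{L})$ into three parts. Pairs inside $B_R$ contribute at most $\eps$. Pairs with one velocity outside $B_R$ and the other in $B_{R_0}$ contribute at most $(-2c_0+C\eps)m$. The remaining pairs contribute at most $C\eps m$. For small $\eps$ this gives $\mu^{\otimes2}(\mathc al{L})\leq-c_0m$. Fixing $\lambda$ small in (\ref{eq: V sharp}), we obtain $c>0$ such that $\mu^{\otimes2}(V^N)\leq-3c$ for large $N$.

For a small enough neighbourhood $\mathcal{O}$ of the constant path, on $\{\mu^N\in\mathcal{O}\}$ we therefore have
\[\mathsf{M}(\lambda\nb\varphi)=\exp N\Big(\lambda(\mu^N_T-\mu^N_0)(\varphi)-\int_0^T(\mu^N_t)^{\otimes2}(V^N)\,dt\Big)\geq e^{2cTN}.\]
Hence $\PP(\mu^N\in\mathcal{O})\leq e^{-2cTN}\PP(\mu^N_0\in\mathcal{O}_0)$. Since $H(M_{1/2})=\frac d2\log2$, Theorem \ref{thm: static} gives the result after $\mathcal{O}$ is shrunk once more.
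\end{proof}

\section{Final Remarks}\label{sec: final}
Although we started the process in equilibrium, Theorem \ref{thm: main} also covers a large class of restricted tensor products. The class contains every finite mixture of centred Maxwellians, and so the generating functions of \cite{Einav} with $\delta$ fixed.
\begin{theorem}
Let $g=e^{\psi-a|v|^2}$, where $a\geq0$ and $\psi$ is continuous and $o(|v|^2)$ at infinity. Under the assumptions of Theorem \ref{thm: main}, start the process from the probability measure proportional to $g^{\otimes N}d\alpha^N$. Then the large deviation principle holds with the good rate function
\[I(f)-f_0(\psi)-\inf_{\mu\in\mathcal{P}}\left(H(\mu)-\mu(\psi)\right).\]
\end{theorem}
\begin{proof}
The new law has a density proportional to $e^{N\mu^N_0(\psi)}$ with respect to the old one, and $\mu\mapsto\mu(\psi)$ is bounded and continuous on $\mathcal{P}$. The claim follows from Varadhan's lemma.
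\end{proof}
The following questions are not answered here.
\begin{itemize}
\item What is the rate function when $\gamma+\nu\geq2$? The proof of Theorem \ref{thm: sharp} suggests that hiding energy is impossible when $\gamma+\nu>2$, and has a finite price per unit time when $\gamma+\nu=2$.
\item When $\gamma>-2$, the functional (\ref{eq: leonard}) is defined on all paths, with a principal value in $\sigma$. Does its sum with $H(f_0)$ equal $I$ on all of them?
\item Does a full large deviation principle hold for deterministic initial data?
\end{itemize}

\appendix
\section{Additional Proofs}
\begin{lemma}\label{lem: existence}
Assume (\ref{eq: kernel}) and fix $N\geq3$. The laws of $\mu^N$ with cutoffs $\Lambda\in[1,\infty)$ form a tight family.
\end{lemma}
\begin{proof}
Let $\phi\in C_b^2$. By (\ref{eq: kappa}), the bracket of the martingale part of $\mu^N_t(\phi)$ grows at a rate bounded independently of $\Lambda$. By (\ref{eq: drift}), the drift is bounded by $D=C\sum_{i<j}|v_i-v_j|^{\gamma+2}$. Under $\alpha^N$ the difference $v_i-v_j$ has a bounded density, and $\gamma+2>-d$, so $D\in L^1(\alpha^N)$. By stationarity, the expected integral of $D$ over any random interval of length $\delta$ is at most $k\delta+T\alpha^N(D\mathbf{1}_{D>k})$, for every $k$. Aldous' criterion and the compactness of $\mathcal{P}$ give tightness.
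\end{proof}

\begin{lemma}\label{lem: half}
For large $N$ and $k=2\lfloor N/4\rfloor$, the law of $(v_1,\dots,v_k)$ under $\alpha^N$ is at most $e^{CN}M_1^{\otimes k}$.
\end{lemma}
\begin{proof}
By the Fubini formula on the Boltzmann sphere \cite[Theorem 2.1]{Einav}, the density of this law is
\[\frac{|\mathbb{S}^{d(N-k-1)-1}|}{|\mathbb{S}^{d(N-1)-1}|}\,\frac{\left(\frac N{N-k}\right)^{d/2}}{(dN)^{dk/2}}\left(1-\frac{\sum_{i\leq k}|v_i|^2}{dN}-\frac{|\sum_{i\leq k}v_i|^2}{dN(N-k)}\right)_+^{\frac{d(N-k-1)-2}2}.\]
Stirling's formula shows that this is at most $e^{CN}$. On its support $M_1^{\otimes k}\geq e^{-CN}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: marginals}]
Let $h\leq H$ be continuous on $\mathcal{P}$. The entropy inequality gives
\[\int h(\mu^N)F^Nd\alpha^N\leq\frac{H_N(F^N)}N+\frac1N\log\int e^{Nh(\mu^N)}d\alpha^N.\]
By Theorem \ref{thm: static} and Varadhan's lemma, the last term has a nonpositive limit. As $H$ is an increasing limit of such functions $h$, the first claim follows.

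By Lemma \ref{lem: half}, the $k$-particle marginal of $F^N\alpha^N$ has entropy at most $CN$ relative to $M_1^{\otimes k}$. By superadditivity, the two particle marginals have bounded entropy relative to $M_1^{\otimes2}$, so their densities are uniformly integrable. As measures they converge weakly to $\int\mu^{\otimes2}\Pi(d\mu)$, and hence they also converge weakly in $L^1$. Their second moments equal $2d$, and $p<2$. Truncation and Egorov's theorem give the second claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: rotations}]
The image measure is invariant under the orthogonal maps that fix $z$, so it is determined by the distribution of $x=\sin(\theta/2)$. The copy $\mathsf{O}_0$ contributes $d\sigma$, under which $x$ has a density proportional to $x^{d-2}(1-x^2)^{(d-3)/2}$.

On $\mathsf{O}_1$ we have $x=yZ$, where $Z$ is the length of the projection of $z/|z|$ on the random plane. It satisfies $\PP(Z>x)=(1-x^2)^{(d-2)/2}$ for $0<x<1$. The density of $x$ on $\mathsf{O}_1$ is $x^{-1-\nu}\EE[Z^\nu;Z>x]$. Therefore
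\[b_0=1+c_d\,x^{-(d-1)-\nu}(1-x^2)^{-(d-3)/2}\,\EE[Z^\nu;Z>x].\]
This function is continuous, is comparable to $\theta^{-(d-1)-\nu}$ near $\theta=0$, and tends to $1$ as $\theta\to\pi$.
\end{proof}

\end{document}
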